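\documentclass[reqno,11pt,a4paper]{amsart}

\usepackage[hmargin=3.5cm,foot=0.7cm]{geometry}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\newcommand{\U}{\mathrm U}
\newcommand{\G}{\mathrm G}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
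\newcommand{\E}{\mathbb{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calH}{\mathcal{H}}

\title[]{Isoperimetric inequalities in hermitian and exceptional integral geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Among convex bodies of given volume, euclidean balls are shown to be the only minimizers of the mean volume of the projections onto the subspaces in any orbit of $\U(m)$, $\SU(m)$, $\G_2$ or $\Spin(7)$. This holds in all dimensions and degrees, and covers complex, Lagrangian, special Lagrangian, associative, coassociative and Cayley subspaces. As a consequence, balls minimize the principal kinematic integral of these groups against an arbitrary second body. The proof rests on a monotonicity formula in which the body evolves by the Gauss curvature flow while the measure on the Grassmannian evolves by the heat flow.
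\end{abstract}

\maketitle

\section{Introduction}

Classical integral geometry consists of identities and of inequalities. The kinematic formulas express mean values over the rigid motions through intrinsic volumes, and the inequalities of Minkowski, Aleksandrov and Fenchel tell how small these mean values can be. Thanks to Alesker's theory of valuations \cite{alesker_irred,alesker_hl}, the identities have been carried over to much smaller groups of motions. Bernig and Fu treated the unitary group \cite{hig}, Bernig the groups $\SU(m)$, $\G_2$ and $\Spin(7)$ \cite{bernig_sun,bernig_g2}, and Kotrbat\'y and Wannerer the group $\Spin(9)$ \cite{kw}. Among the curved spaces, complex space forms were settled by Bernig, Fu and Solanes \cite{bfs}, and the exceptional spheres by Solanes and Wannerer \cite{sw}. The present paper is about the inequalities.

Let $H\subset \mathrm O(n)$ be a compact group that is transitive on the unit sphere, and let $\overline H=H\ltimes\R^n$, so that $(\R^n,\overline H)$ is a flat isotropic space. The connected groups of this kind are
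$$\SO(n),\ \U(m),\ \SU(m),\ \G_2,\ \Spin(7),$$
$$\Sp(m),\ \Sp(m)\U(1),\ \Sp(m)\Sp(1),\ \Spin(9).$$
Write $K|E$ for the orthogonal projection of a convex body $K$ onto a subspace $E\in\Gr_k=\Gr_k(\R^n)$, and $dg$ for the Haar probability measure of $H$. The mean of $\vol_k(K|gE)$ over $g\in H$ measures the affine planes in the $\overline H$-orbit of $E^\perp$ that meet $K$. For $H=\SO(n)$ it is a multiple of the intrinsic volume $V_k(K)$, and it satisfies
\begin{equation}\label{eq_main}
 \int_H\vol_k(K|gE)\,dg\ \geq\ \omega_k\left(\frac{\vol_n(K)}{\omega_n}\right)^{k/n},
\end{equation}
where $\omega_k$ is the volume of the $k$-dimensional unit ball. For $k=1$ this is Urysohn's inequality, and for $k=n-1$ the isoperimetric inequality; see \cite[Section 7.4]{schneider}. For a smaller group the left-hand side depends on the orbit of $E$, but balls still give equality. This raises the following question.

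\bigskip

\textit{Does the sharp inequality \eqref{eq_main} hold for each single orbit of a group that is transitive on the sphere?}

\bigskip

A positive answer refines the classical inequality, which is recovered by averaging over $E$. The usual tools do not seem to reach it. Steiner symmetrization, as used by Milman and Yehudayoff \cite{my} for the affine quermassintegrals, needs a measure on $\Gr_k$ that is invariant under reflections. Saroglou and Wannerer \cite{saroglou} observed its failure for the dual problem of complex and quaternionic sections. The Brascamp--Lieb inequality does apply to every orbit, but it gives the constant $1$ in place of $\omega_k\,\omega_n^{-k/n}>1$. The closest earlier work is that of Abardia and Wannerer \cite{aw}. They proved Aleksandrov--Fenchel inequalities for unitary valuations of degrees $2$ and $3$, under restrictions on the K\"ahler angle, and derived isoperimetric inequalities from them. We know of no earlier result covering all degrees and all orbits of a group other than $\SO(n)$.

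We answer the question for the hermitian and the two exceptional groups in the first row of the list, and in two degrees for the remaining ones.

\begin{Theorem}\label{Theorem_main}
Let $H$ be $\U(m)$ or $\SU(m)$ acting on $\C^m$ with $m\geq 2$, or $\G_2$ acting on $\R^7$, or $\Spin(7)$ acting on $\R^8$. Then \eqref{eq_main} holds for every $1\leq k\leq n-1$, every $E\in\Gr_k$ and every convex body $K$. If $K$ has interior points, then equality holds if and only if $K$ is a ball.

The same is true for the groups $\Sp(m)$, $\Sp(m)\U(1)$, $\Sp(m)\Sp(1)$ and $\Spin(9)$ when $k=2$ or $k=n-2$.
\end{Theorem}

For example, balls minimize the mean volume of the projections onto the complex subspaces of any given dimension, and also onto the Lagrangian subspaces of $\C^m$. From Theorem~\ref{Theorem_main} we deduce an isoperimetric inequality for the principal kinematic formula.

\begin{Theorem}\label{Theorem_kinematic}
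Let $H$ be one of the groups in the first part of Theorem~\ref{Theorem_main}. Let $K,L$ be convex bodies, and let $B$ be a ball with the same volume as $K$. Then
$$\int_{\overline H}\chi(K\cap \bar gL)\,d\bar g\ \geq\ \int_{\overline H}\chi(B\cap \bar gL)\,d\bar g .$$
If $K$ has interior points and $L$ is not a point, then equality holds if and only if $K$ is a ball.
\end{Theorem}

Here $d\bar g$ is the product of $dg$ with Lebesgue measure, so that the right-hand side equals $\vol_n(B+L)$.

The main ingredient is a monotonicity formula. For a measure $\rho$ on $\Gr_k$ put
$$\mu_\rho(K)=\frac1{\omega_k}\int_{\Gr_k}\vol_k(K|F)\,d\rho(F),\qquad r(K)=\left(\frac{\vol_n(K)}{\omega_n}\right)^{1/n}.$$
Call a function on $\Gr_k$ \emph{quadratic} if it is a quadratic form in the Pl\"ucker coordinates. Klain functions and the Laplacian $\Delta$ of $\Gr_k$ are recalled in Section~\ref{Sect_Background}.

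\begin{Theorem}\label{Theorem_monotone}
Let $H\subset\mathrm O(n)$ be compact and transitive on the sphere, and let $2\leq k\leq n-2$. Let $\rho$ be an $H$-invariant probability measure on $\Gr_k$ such that the Klain function of $\mu_\rho$ is quadratic. Let $K_t$, $0\le t<T$, be smooth convex bodies of positive curvature that evolve by the Gauss curvature flow, and put
$$r_t=r(K_t),\qquad s(t)=\frac12\log\frac{r_0}{r_t},\qquad \rho_t=e^{s(t)\Delta}\rho .$$
Then $r_t^{\,n-k}\big(\mu_{\rho_t}(K_t)-r_t^k\big)$ is a non-increasing function of $t$.
\end{Theorem}

Proving inequalities through curvature flows is a well-established method; see Andrews \cite{andrews}, Schulze \cite{schulze}, and Guan and Li \cite{guan_li}. The new point is that the functional moves along with the body. The first variation of $\mu_\rho$ at a unit normal $u$ involves only the subspaces that contain $u$, and these need not be evenly distributed around $u$. The heat flow supplies a second term, involving the subspaces orthogonal to $u$, whose distribution is exactly complementary. The two terms are then combined by the determinant inequality familiar from the Brascamp--Lieb theorem, cf.\ \cite{barthe}.

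We do not settle the question for the quaternionic groups and $\Spin(9)$ in the degrees $3\leq k\leq n-3$, where we cannot guarantee quadratic Klain functions. Nor do we treat curved isotropic spaces. For the perimeter in the non-compact ones, see Kalaj \cite{kalaj}.

\section{Background}\label{Sect_Background}

Throughout, $j=n-k$. Integrals over spheres, Grassmannians and flag manifolds refer to the invariant probability measure, unless the Hausdorff measure $\calH^{k-1}$ is written. The orthogonal projection onto $F$ is denoted by $P_F$, and the unit sphere of $F$ by $S(F)$.

\subsection{Support functions}
Let $\calK^{sm}$ be the set of convex bodies with smooth boundary of positive curvature. It is dense in the space of all convex bodies. The support function $h=h_K$ of $K\in\calK^{sm}$ is smooth away from the origin. Its Hessian $D^2h(x)$ is homogeneous of degree $-1$ and has kernel $\R x$. For $u\in S^{n-1}$ we write
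$$A_K(u)=D^2h(u)|_{u^\perp}.$$
This is a positive definite form, whose determinant is the reciprocal Gauss curvature. Every positive definite form on $u^\perp$ arises in this way from an ellipsoid. For a subspace $G\subset u^\perp$, let $\det_GA$ be the determinant of the restriction of $A$ to $G$.

The support function of $K|F$ is $h|_F$. Along a smooth family of bodies,
\begin{equation}\label{eq_first_variation}
 \frac{d}{dt}\vol_k(K_t|F)=\int_{S(F)}\dot h\;{\det}_{F\cap u^\perp}A_{K_t}(u)\;d\calH^{k-1}(u).
\end{equation}
On $S(F)$ the form $A'=A_K(u)|_{F\cap u^\perp}$ equals $\nabla^2h+h\,\Id$, and its cofactor tensor $\cof A'$ is divergence free. We refer to \cite{schneider} for this material.

\subsection{Valuations and Klain functions}
Let $\Val_k$ be the space of continuous, translation-invariant, $k$-homogeneous valuations on convex bodies, and let $\Val_k^H$ be the subspace of $H$-invariant ones. The Klain function of $\phi\in\Val_k$ is defined by
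$$\phi(K)=\Kl_\phi(W)\vol_k(K),\qquad K\subset W\in\Gr_k .$$
By Klain's theorem \cite{klain}, an even valuation in $\Val_k$ is determined by its Klain function.

For $F\in\Gr_k$ let $\xi_F=\pm e_1\wedge\dots\wedge e_k$, where $e_1,\dots,e_k$ is an orthonormal basis of $F$. The valuation $\mu_\rho$ is even, and its Klain function is $\omega_k^{-1}C\rho$, where
$$C\rho(W)=\int_{\Gr_k}|\langle\xi_W,\xi_F\rangle|\,d\rho(F)$$
is the cosine transform. We identify a function $f$ with the measure $f\,dF$. If $\rho^\perp$ is the image of $\rho$ under $F\mapsto F^\perp$, then
\begin{equation}\label{eq_perp}
 C(\rho^\perp)(W^\perp)=C\rho(W).
\end{equation}

\subsection{Quadratic functions}
\begin{Definition}
The space $\calQ_k$ of quadratic functions consists of the functions $F\mapsto Q(\xi_F)$ on $\Gr_k$, where $Q$ is a real quadratic form on $\bigwedge^k\R^n$.
\end{Definition}

This space contains the constants and is $\mathrm O(n)$-invariant. The Hodge star shows that $F\mapsto F^\perp$ identifies $\calQ_k$ with $\calQ_j$.

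Every $q\in\calQ_k$ is the Klain function of an even valuation $\phi_q\in\Val_k$ whose value on a polytope $P$ is
\begin{equation}\label{eq_angular}
 \phi_q(P)=\sum_{\dim\Phi=k}q(\overline\Phi)\,\gamma(\Phi,P)\vol_k(\Phi).
\end{equation}
The sum runs over the $k$-faces of $P$; here $\overline\Phi\in\Gr_k$ is parallel to $\Phi$, and $\gamma(\Phi,P)$ is the exterior angle. These are the constant coefficient valuations of \cite{hig}; see also \cite{wannerer_angular}. They are obtained by integrating a constant $n$-form over the set of pairs $(x,y)$ with $x\in K$ and $y$ a vector of length at most $1$ in the normal cone of $K$ at $x$. Note that $\phi_1=V_k$.

\subsection{The two flows}
We give $\Gr_k$ the invariant metric that induces the Hilbert--Schmidt norm on $T_F\Gr_k=\Hom(F,F^\perp)$. Let $\Delta\leq0$ be its Laplacian. Since $L^2(\Gr_k)$ is multiplicity free under $\mathrm O(n)$, the symmetric operators $C$ and $\Delta$ act by scalars on each irreducible summand. Hence they commute, and both preserve $\calQ_k$ and its orthogonal complement.

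If $\rho$ is an $H$-invariant probability measure and $s>0$, then $e^{s\Delta}\rho$ is a smooth $H$-invariant probability density. It converges weakly to $\rho$ as $s\to0$. By the positivity of the heat kernel,
\begin{equation}\label{eq_heat}
 e^{s\Delta}\rho\geq\theta(s)\qquad\text{for some }\theta(s)\in(0,1).
\end{equation}
If $C\rho\in\calQ_k$, then also $Ce^{s\Delta}\rho=e^{s\Delta}C\rho\in\calQ_k$.

The Gauss curvature flow is the equation
$$\partial_th_{K_t}=-\frac1{\det A_{K_t}}.$$

\begin{Theorem}[Tso \cite{tso}]\label{Theorem_tso}
For every $K_0\in\calK^{sm}$ the Gauss curvature flow has a smooth solution $K_t\in\calK^{sm}$, $0\leq t<T$, which shrinks to a point as $t\to T$.
\end{Theorem}

The bodies $K_t$ are nested. By \eqref{eq_first_variation} with $F=\R^n$, their volume decreases at the constant rate $n\omega_n$. Thus $r_t=r(K_t)$ satisfies
\begin{equation}\label{eq_r}
 \dot r=-r^{1-n}.
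\end{equation}

\section{Projections and curvature integrals}\label{Sect_identities}

In this section $2\leq k\leq n-2$, and $f$ is a smooth real function on $\Gr_k$. We prove an integral identity (Corollary~\ref{cor_identity}) and a pointwise inequality (Proposition~\ref{prop_pointwise}).

\subsection{Two curvature functions}
For $u\in S^{n-1}$ and a positive definite form $A$ on $u^\perp$ put
$$\tau_f(u,A)=\int_{F\ni u}f(F)\,{\det}_{F\cap u^\perp}A\;dF,\qquad
\sigma_f(u,A)=\int_{F\subset u^\perp}f(F)\,{\det}_FA\;dF .$$
Since $\calH^{k-1}(S^{k-1})=k\omega_k$, equation \eqref{eq_first_variation} gives
\begin{equation}\label{eq_variation_mu}
 \frac d{dt}\mu_f(K_t)=k\int_{S^{n-1}}\dot h(u)\,\tau_f(u,A_{K_t}(u))\,du .
\end{equation}

\begin{Lemma}\label{lemma_reduction}
Suppose that $Cf\in\calQ_k$, and let $q$ be the orthogonal projection of $f$ onto $\calQ_k$. Then
$$\mu_f=\mu_q,\qquad \mu_{\Delta f}=\mu_{\Delta q},\qquad \tau_f=\tau_q,\qquad \sigma_f=\sigma_q .$$
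\end{Lemma}

\begin{proof}
Put $d=f-q$. The function $Cd=Cf-Cq$ belongs to $\calQ_k$, and it is orthogonal to $\calQ_k$ because $d$ is. Hence $Cd=0$ and $C\Delta d=0$. By Klain's theorem $\mu_d=\mu_{\Delta d}=0$.

In \eqref{eq_variation_mu} the variation $\dot h$ is an arbitrary smooth function. Therefore $\tau_d(u,A_K(u))=0$ for all $K\in\calK^{sm}$ and all $u$, that is, $\tau_d=0$.

By \eqref{eq_perp} we also have $C(d^\perp)=0$, so the same argument on $\Gr_j$ gives $\tau_{d^\perp}=0$. Jacobi's identity for complementary minors states that $\det_FA=\det A\cdot\det_{F^\perp\cap u^\perp}A^{-1}$ for $F\subset u^\perp$. Consequently
\[
\sigma_d(u,A)=\det A\cdot\tau_{d^\perp}(u,A^{-1})=0. \qedhere
\]
\end{proof}

By a \emph{flag} we mean a triple $(u,v,F')$, where $u,v$ are orthonormal vectors and $F'$ is a $(k-1)$-dimensional subspace orthogonal to both. We abbreviate $F'\oplus\R v$ to $F'\oplus v$, and write $\E$ for the mean over all flags. For $K\in\calK^{sm}$ define
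\begin{align*}
 X_f(K)&=\E\big[f(F'\oplus u)\,{\det}_{F'\oplus v}A_K(u)\big],\\
 Y_f(K)&=\E\big[f(F'\oplus v)\,{\det}_{F'\oplus v}A_K(u)\big]=\int_{S^{n-1}}\sigma_f(u,A_K(u))\,du .
\end{align*}

\subsection{The Laplacian of the projection function}

\begin{Proposition}\label{prop_laplace}
On $\calK^{sm}$ we have $\mu_{\Delta f}=kj\,(X_f-\mu_f)$.
\end{Proposition}

\begin{proof}
Fix $K\in\calK^{sm}$ and consider the smooth function $p(F)=\vol_k(K|F)$. We compute $\Delta p$ at a given $F$ in the chart that assigns to $Z\in\Hom(F,F^\perp)$ its graph $F_Z$. The map $Z\mapsto-Z$ is an isometry, so the Christoffel symbols vanish at $Z=0$, and there $\Delta$ is the flat Laplacian in $Z$.

Let $K_Z\subset F$ be the body with support function $w\mapsto h(w+Zw)$. It is the image of $K|F_Z$ under the adjoint of $\Id+Z\colon F\to F_Z$. Thus
$$p(F_Z)=\det(\Id+Z^*Z)^{-1/2}\vol_k(K_Z).$$
The first factor is $1-\frac12|Z|^2+O(|Z|^4)$, whence
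\begin{equation}\label{eq_laplace_1}
 \Delta p(F)=\Delta_Z\vol_k(K_Z)\big|_{Z=0}-kj\,p(F).
\end{equation}

Let $u_1,\dots,u_k$ be orthonormal linear coordinates on $F$, let $e\in F^\perp$ be a unit vector, and put $Z_au=u_ae$. On $S(F)$, the first and second derivatives of the support function of $K_{tZ_a}$ at $t=0$ are
$$\varphi_a=u_a\,\partial_eh,\qquad \psi_a=u_a^2\,A_K(u)(e,e).$$
Differentiating \eqref{eq_first_variation} and integrating by parts, we get
\begin{multline*}
\frac{d^2}{dt^2}\Big|_{t=0}\vol_k(K_{tZ_a})\\
=\int_{S(F)}\Big(\psi_a\det A'+\varphi_a^2\tr\cof A'-\cof A'(\nabla\varphi_a,\nabla\varphi_a)\Big)\,d\calH^{k-1}.
\end{multline*}
Now sum over $a$. On $S(F)$ we have $\sum u_a^2=1$, $\sum u_a\nabla u_a=0$ and $\sum\nabla u_a\otimes\nabla u_a=\Id$. Hence
$$\sum_a\varphi_a^2=(\partial_eh)^2,\qquad \sum_a\nabla\varphi_a\otimes\nabla\varphi_a=(\partial_eh)^2\,\Id+z\otimes z,$$
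where $z=\nabla\partial_eh$ is the restriction of $A_K(u)(e,\cdot)$ to $F'=F\cap u^\perp$. The terms containing $(\partial_eh)^2$ cancel, and the integrand becomes
$$A_K(u)(e,e)\det A'-\cof A'(z,z)={\det}_{F'\oplus e}A_K(u).$$
This is a quadratic form in $e$. Its sum over an orthonormal basis of $F^\perp$ is therefore $j$ times its mean over $S(F^\perp)$. By \eqref{eq_laplace_1},
$$\Delta p(F)=kj\,\omega_k\int_{S(F)}\int_{S(F^\perp)}{\det}_{F'\oplus v}A_K(u)\,dv\,du-kj\,p(F).$$
Multiply by $f(F)/\omega_k$, integrate over $\Gr_k$, and use the symmetry of $\Delta$.
\end{proof}

\subsection{Quadratic densities}
For a flag $(u,v,F')$ and $\vartheta\in[0,\frac\pi2]$ let
$$F_\vartheta=F'\oplus(\sin\vartheta\,u+\cos\vartheta\,v).$$
The only property of quadratic functions that we need in this section is the following. Since $\xi_{F_\vartheta}=\xi_{F'}\wedge(\sin\vartheta\,u+\cos\vartheta\,v)$, every $q\in\calQ_k$ satisfies
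\begin{equation}\label{eq_quadratic}
 q(F_\vartheta)=\sin^2\vartheta\;q(F'\oplus u)+\cos^2\vartheta\;q(F'\oplus v)+(\text{a term odd in }v).
\end{equation}

\begin{Proposition}\label{prop_slices}
If $q\in\calQ_k$, then $(k+2)\mu_q=kX_q+2Y_q$ on $\calK^{sm}$.
\end{Proposition}

\begin{proof}
Fix $K\in\calK^{sm}$, $F\in\Gr_k$ and a unit vector $y\in F^\perp$. The function $w\mapsto h(w+y)$ on $F$ has positive definite Hessian, so its gradient $P_F\nabla h(w+y)$ is injective. The gradient takes values in $K|F$. It attains every interior point $x$ of $K|F$, because $h(w+y)-\langle x,w\rangle\to\infty$ as $|w|\to\infty$. Therefore
$$\vol_k(K|F)=\int_F\det\big(D^2h(w+y)|_F\big)\,dw .$$

Write $w=\tan\vartheta\,e$ with $e\in S(F)$, and put
$$u=\sin\vartheta\,e+\cos\vartheta\,y,\qquad v=\cos\vartheta\,e-\sin\vartheta\,y,\qquad F'=F\cap e^\perp .$$
Then $w+y=u/\cos\vartheta$ and $e=\sin\vartheta\,u+\cos\vartheta\,v$, so $F=F_\vartheta$. Since $D^2h(u)$ annihilates $u$,
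$$\det\big(D^2h(w+y)|_F\big)=\cos^{k+2}\vartheta\;{\det}_{F'\oplus v}A_K(u),$$
while $dw=k\omega_k\tan^{k-1}\vartheta\,\cos^{-2}\vartheta\,d\vartheta\,de$.

We multiply by $q(F)/\omega_k$ and average over $F$ and $y$. For fixed $\vartheta$, the flag $(u,v,F')$ is uniformly distributed. Thus
$$\mu_q(K)=\int_0^{\pi/2}\E\big[q(F_\vartheta)\,{\det}_{F'\oplus v}A_K(u)\big]\;k\sin^{k-1}\vartheta\,\cos\vartheta\;d\vartheta .$$
Insert \eqref{eq_quadratic}. The odd term has mean zero. The integrals of $\sin^2\vartheta$ and $\cos^2\vartheta$ against $k\sin^{k-1}\vartheta\cos\vartheta\,d\vartheta$ are $\frac k{k+2}$ and $\frac2{k+2}$.
\end{proof}

\begin{Corollary}\label{cor_identity}
If $Cf\in\calQ_k$, then $\mu_{\Delta f}=2j\,(\mu_f-Y_f)$ on $\calK^{sm}$.
\end{Corollary}

\begin{proof}
By Lemma~\ref{lemma_reduction} we may assume that $f\in\calQ_k$. Now eliminate $X_f$ from Propositions~\ref{prop_laplace} and \ref{prop_slices}.
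\end{proof}

\subsection{The pointwise inequality}
Suppose now that $H\subset\mathrm O(n)$ is compact and transitive on the sphere, and that $f$ is $H$-invariant with $\int f=1$. The functions $\tau_f(u,\Id)$ and $\sigma_f(u,\Id)$ of $u$ are $H$-invariant and have mean $1$. Hence
\begin{equation}\label{eq_mass}
 \int_{F\ni u}f\,dF=\int_{F\subset u^\perp}f\,dF=1\qquad\text{for every }u\in S^{n-1}.
\end{equation}
Consider the symmetric operators
$$a_f(u)=\int_{F\ni u}f(F)\,P_{F\cap u^\perp}\,dF,\qquad b_f(u)=\int_{F\subset u^\perp}f(F)\,P_F\,dF$$
on $u^\perp$. In general neither is a multiple of the identity, but they complement each other.

\begin{Lemma}\label{lemma_balance}
If moreover $Cf\in\calQ_k$, then $k\,a_f(u)+j\,b_f(u)=k\,\Id$.
\end{Lemma}

\begin{proof}
The operators $a_f(u)$ and $b_f(u)$ are the derivatives of $\tau_f(u,\cdot)$ and $\sigma_f(u,\cdot)$ at $A=\Id$. By Lemma~\ref{lemma_reduction} we may therefore replace $f$ by its projection $q\in\calQ_k$, which is again $H$-invariant and has integral $1$. The symmetric operator $\int q(F)P_F\,dF$ on $\R^n$ commutes with $H$ and has trace $k$, so
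\begin{equation}\label{eq_isotropy}
 \int_{\Gr_k}q(F)\,P_F\,dF=\frac kn\,\Id .
\end{equation}

Fix $u$, write $a=a_q(u)$ and $b=b_q(u)$, and let $\E$ denote means with $u$ fixed. A uniformly distributed $F\in\Gr_k$ can be written as $F_\vartheta$, where $(v,F')$ is uniformly distributed and independent of $x=\cos^2\vartheta=|P_{F^\perp}u|^2$. The variable $x$ has the beta distribution with parameters $j/2$ and $k/2$, so that
$$\E\,x=\frac jn,\qquad \E\,x(1-x)=\frac{jk}{n(n+2)},\qquad \E\,x^2=\frac{j(j+2)}{n(n+2)} .$$
The restriction of the form $P_{F_\vartheta}$ to $u^\perp$ is $P_{F'}+x\,v\otimes v$. With $q_1=q(F'\oplus u)$ and $q_0=q(F'\oplus v)$, equations \eqref{eq_quadratic} and \eqref{eq_isotropy} give
$$\frac kn\,\Id=\E\big[\big((1-x)q_1+xq_0\big)\big(P_{F'}+x\,v\otimes v\big)\big]\qquad\text{on }u^\perp .$$

Given $F'$, the vector $v$ is uniformly distributed in the unit sphere of the $j$-dimensional space $(F'\oplus u)^\perp$. Given $G=F'\oplus v$, it is uniformly distributed in $S(G)$. Using \eqref{eq_mass}, we obtain
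$$\E[q_1P_{F'}]=a,\qquad \E[q_1\,v\otimes v]=\frac{\Id-a}j,$$
$$\E[q_0P_{F'}]=\frac{k-1}k\,b,\qquad \E[q_0\,v\otimes v]=\frac bk .$$
Substituting and multiplying by $n(n+2)$ yields
$$k(n+2)\,\Id=k(n+2)\,a+k(\Id-a)+\frac jk\big((k-1)(n+2)+j+2\big)\,b .$$
Since $(k-1)(n+2)+j+2=k(n+1)$, the claim follows on dividing by $n+1$.
\end{proof}

\begin{Proposition}\label{prop_pointwise}
Let $f\geq0$ be smooth and $H$-invariant, with $\int f=1$ and $Cf\in\calQ_k$. Then, for every $u\in S^{n-1}$ and every positive definite form $A$ on $u^\perp$,
$$\tau_f(u,A)^k\,\sigma_f(u,A)^j\geq(\det A)^k .$$
\end{Proposition}

\begin{proof}
Let $G\subset u^\perp$ be a subspace, and let $(e_i)$ be an orthonormal basis of $G$ that diagonalizes $A|_G$. By the concavity of the logarithm,
$$\log{\det}_GA=\sum_i\log\langle Ae_i,e_i\rangle\geq\sum_i\langle(\log A)e_i,e_i\rangle=\tr(P_G\log A).$$
By \eqref{eq_mass}, both $\tau_f$ and $\sigma_f$ are means of such determinants with respect to probability measures. Jensen's inequality gives
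$$\log\tau_f(u,A)\geq\tr\big(a_f(u)\log A\big),\qquad \log\sigma_f(u,A)\geq\tr\big(b_f(u)\log A\big).$$
Add $k$ times the first inequality to $j$ times the second, and apply Lemma~\ref{lemma_balance}.
\end{proof}

\section{The monotonicity formula}

\begin{proof}[Proof of Theorem~\ref{Theorem_monotone}]
Put $y(t)=\mu_{\rho_t}(K_t)$. This function is continuous on $[0,T)$ and smooth on $(0,T)$. For $t>0$ the measure $\rho_t$ has a density $f$ that satisfies the hypotheses of Proposition~\ref{prop_pointwise}. By \eqref{eq_r} we have $\dot s=\frac12r^{-n}$. Writing $A=A_{K_t}(u)$, we get from \eqref{eq_variation_mu} and Corollary~\ref{cor_identity}
\begin{align*}
 \dot y&=-k\int_{S^{n-1}}\frac{\tau_f(u,A)}{\det A}\,du+\frac1{2r^n}\,\mu_{\Delta f}(K_t)\\
 &=\frac{j}{r^n}\,y-\int_{S^{n-1}}\left(k\,\frac{\tau_f(u,A)}{\det A}+j\,\frac{\sigma_f(u,A)}{r^n}\right)du .
\end{align*}
By the inequality of arithmetic and geometric means and Proposition~\ref{prop_pointwise}, the last integrand is at least
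$$n\left(\frac{\tau_f(u,A)}{\det A}\right)^{k/n}\left(\frac{\sigma_f(u,A)}{r^n}\right)^{j/n}\geq\frac n{r^j}.$$
Using \eqref{eq_r} once more, we conclude that
\[
 \frac d{dt}\big(r^jy-r^n\big)=r^j\dot y-j\,r^{j-n}y+n\leq0 .\qedhere
\]
\end{proof}

\begin{Theorem}\label{Theorem_general}
Let $H$, $k$ and $\rho$ be as in Theorem~\ref{Theorem_monotone}. Then
$$\mu_\rho(K)\geq r(K)^k$$
for every convex body $K$. If $K$ has interior points, then equality holds if and only if $K$ is a ball.
\end{Theorem}

\begin{proof}
Let $K\in\calK^{sm}$ and run the flow of Theorem~\ref{Theorem_tso} from $K_0=K$. By Theorem~\ref{Theorem_monotone},
\begin{equation}\label{eq_deficit}
 r_0^j\big(\mu_\rho(K)-r_0^k\big)\geq r_t^j\big(\mu_{\rho_t}(K_t)-r_t^k\big).
\end{equation}
The right-hand side is at least $-r_t^n$, which tends to $0$ as $t\to T$. This proves the inequality on $\calK^{sm}$, and hence for all convex bodies by continuity. Balls clearly give equality.

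For the converse, fix $\lambda\in(0,1)$ and let $\theta=\theta(-\frac12\log\lambda)$ be as in \eqref{eq_heat}. Given $K\in\calK^{sm}$, let $t$ be the time at which $r_t=\lambda r_0$, and put $L=K_t\subset K$. The density of $\rho_t$ can be written as $\theta+(1-\theta)f'$, where $f'$ is an $H$-invariant probability density with $Cf'\in\calQ_k$. By the first part, $\mu_{f'}(L)\geq r(L)^k$. Let $\mu_1$ be the valuation given by the constant density $1$, a multiple of $V_k$. Then \eqref{eq_deficit} implies
\begin{equation}\label{eq_stability}
 \mu_\rho(K)-r(K)^k\geq\lambda^j\,\theta\,\big(\mu_1(L)-r(L)^k\big),\qquad L\subset K,\quad r(L)=\lambda\,r(K).
\end{equation}
By approximation and Blaschke's selection theorem, every convex body $K$ contains a convex body $L$ for which \eqref{eq_stability} holds.

Suppose that $K$ has interior points and $\mu_\rho(K)=r(K)^k$. Then $L$ has interior points and gives equality in the classical inequality $\mu_1(L)\geq r(L)^k$. Hence $L$ is a ball \cite[Section 7.4]{schneider}. Thus $K$ contains a ball of radius $\lambda\,r(K)$ for every $\lambda<1$. It therefore contains a ball of its own volume, and coincides with it.
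\end{proof}

\section{Isoperimetric inequalities in flat isotropic spaces}

\subsection{Invariant valuations}
The following statement is a consequence of the known classification theorems.

\begin{Proposition}\label{prop_groups}
Let $H$ be $\U(m)$, $\SU(m)$ with $m\geq2$, $\G_2$ or $\Spin(7)$, and let $k$ be arbitrary. Or let $H$ be one of the remaining groups of Theorem~\ref{Theorem_main}, and let $k\in\{2,n-2\}$. Then every real-valued $\phi\in\Val_k^H$ is even and has a quadratic Klain function.
\end{Proposition}

\begin{proof}
Evenness is part of the classification results quoted below. Alesker's duality \cite{alesker_hl} is an isomorphism $\Val_k^H\to\Val_{n-k}^H$ that acts on Klain functions by $W\mapsto W^\perp$. So we may assume $k\leq n/2$. We write $\xi=\xi_W$.

The space $\Val_k^{\U(m)}$ is spanned by the Tasaki valuations \cite{hig}. Their Klain functions are the elementary symmetric functions of the squared cosines of the K\"ahler angles of $W$. If $\omega$ is the K\"ahler form, the $p$-th of these functions is the squared norm of the contraction of $\xi$ with $\omega^p/p!$. It is therefore quadratic.

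By \cite{bernig_sun}, further $\SU(m)$-invariant valuations occur only in degree $m$. Their Klain functions are spanned by the real and imaginary parts of $\Upsilon(\xi)^2$ and, for even $m$, of $\Upsilon(\xi)\,\omega^{m/2}(\xi)$. Here $\Upsilon$ is the complex volume form.

By \cite{bernig_g2}, the invariant valuations of $\G_2$ and $\Spin(7)$ are spanned by the intrinsic volumes together with valuations whose Klain functions are $\varphi(\xi)^2$. Here $\varphi$ is the associative or the coassociative form for $\G_2$, and the Cayley form for $\Spin(7)$.

The quaternionic groups contain $\Sp(m)$, and $\Sp(1)=\SU(2)$. For $m\geq2$ we have $\dim\Val_2^{\Sp(m)}=7$ by \cite{bernig_quat}. Let $\omega_I,\omega_J,\omega_K$ be the three K\"ahler forms. As $W$ varies, the vector $(\omega_I(\xi),\omega_J(\xi),\omega_K(\xi))$ fills the unit ball of $\R^3$. Hence the six products of its components and the constant $1$ are linearly independent invariant elements $q\in\calQ_2$. The corresponding valuations $\phi_q$ form a basis.

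Finally, $\dim\Val_2^{\Spin(9)}=2$ by \cite{bernig_voide}. A basis is given by the valuations $\phi_q$, where $q$ is either $1$ or the sectional curvature of the octonionic projective plane.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Theorem_main}]
For $k=1$ and $k=n-1$ the group $H$ is transitive on $\Gr_k$, and the statement is classical. Otherwise let $\rho$ be the invariant probability measure on the orbit of $E$. Then $\mu_\rho\in\Val_k^H$ has a quadratic Klain function by Proposition~\ref{prop_groups}, and Theorem~\ref{Theorem_general} applies.
\end{proof}

\subsection{The principal kinematic integral}

\begin{proof}[Proof of Theorem~\ref{Theorem_kinematic}]
In terms of mixed volumes,
$$\int_{\overline H}\chi(K\cap\bar gL)\,d\bar g=\int_H\vol_n(K-gL)\,dg=\sum_{k=0}^n\binom nk\int_HV\big(K[k],-gL[j]\big)\,dg .$$
The terms with $k=0$ and $k=n$ do not change when $K$ is replaced by $B$. For $1\leq k\leq n-1$, the difference
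$$\phi(L)=\binom nk\int_H\Big(V\big(K[k],-gL[j]\big)-V\big(B[k],-gL[j]\big)\Big)\,dg$$
is an element of $\Val_j^H$. Its Klain function is
$$q(W)=\int_H\vol_k(K|gW^\perp)\,dg-\omega_k\,r(K)^k,\qquad W\in\Gr_j .$$
By Theorem~\ref{Theorem_main}, $\varepsilon=\min q\geq0$, and $\varepsilon>0$ if $K$ has interior points and is not a ball.

By Proposition~\ref{prop_groups} and Klain's theorem, $q\in\calQ_j$ and $\phi=\phi_q$. Formula \eqref{eq_angular} gives $\phi(L)\geq\varepsilon\,V_j(L)$ for polytopes, and hence for all convex bodies. This proves the inequality. The case of equality follows from the term $j=1$, since $V_1(L)>0$ unless $L$ is a point.
\end{proof}

\subsection{An explicit form for $\G_2$}
Combined with the kinematic formulas, our results bound the classical isoperimetric deficits from below by the new invariant valuations. We spell this out for $\G_2$, in the notation of \cite{sw}. Let $\varphi$ be the associative form on $\R^7$. Let $\nu_3'$ and $\nu_4'$ be the invariant valuations with Klain functions $5\varphi(\xi)^2-1$ and $5(*\varphi)(\xi)^2-1$.

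\begin{Corollary}
For $k=3,4$ and every convex body $K\subset\R^7$,
$$V_k(K)-8\,\omega_k\,r(K)^k\ \geq\ \max\Big\{\frac1{64}\,\nu_k'(K),\ -\frac1{16}\,\nu_k'(K)\Big\}.$$
\end{Corollary}

\begin{proof}
By \cite{bernig_g2}, see also \cite{sw}, the part of bidegree $(k,7-k)$ of the principal kinematic formula for $\G_2$ is
$$\frac18\,V_k\otimes V_{7-k}+\frac1{512}\,\nu_k'\otimes\nu_{7-k}'.$$
Evaluating it on $K$ and a unit cube in $E^\perp$ gives
$$\int_{\G_2}\vol_k(K|gE)\,dg=\frac18\Big(V_k(K)+\frac{c}{64}\,\nu_k'(K)\Big),\qquad c=\Kl_{\nu_{7-k}'}(E^\perp).$$
As $E$ varies, $c$ takes the values $-1$ and $4$. Apply Theorem~\ref{Theorem_main} to these two orbits.
\end{proof}

\end{document}
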